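\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\ot{\otimes}
\def\<{\langle}
\def\>{\rangle}
\def\al{\alpha}
\def\Uqg{U_q(\widehat{\mathfrak g})}
\def\Uqgln{U_q(\widehat{\mathfrak{gl}}_N)}
\def\DD{\Delta^{(D)}}
\def\cF{{\mathcal F}}
\def\cJ{{\mathcal J}}
\def\cK{{\mathcal K}}
\def\cR{{\mathcal R}}
\def\cO{{\mathcal O}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\bR{{\mathbb R}}
\def\w{\mathbf{w}}
\def\id{{\rm id}}
\def\tr{{\rm tr}}
\def\pf{\noindent{\it Proof.}\enspace}
\def\qed{\hfill$\square$\medskip}

\begin{document}

\begin{center}
{\Large\bf Off-shell Bethe vectors and Drinfeld currents\\[4pt]
for an arbitrary simple Lie algebra}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
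\end{center}

\begin{abstract}
In this paper we give a trace formula for off-shell Bethe vectors of every
untwisted quantum affine algebra. We prove that on any weight singular vector it
agrees with the projection of a product of Drinfeld currents. At solutions of
the Bethe equations these vectors are shown to be eigenvectors of all transfer
matrices. For a non-resonant twist we express every eigenvector through them,
and for generic spin chains with enough sites of each fundamental type we show
that they form a basis.
\end{abstract}

\section{Introduction}

An off-shell Bethe vector, or weight function, for $\Uqgln$ can be written in
two ways. The nested Bethe ansatz \cite{KR} leads to the trace formula of
\cite{TV1}, a matrix element of a product of $L$-operators and $R$-matrices.
In \cite{EKP} a weight function is obtained by projecting a product of Drinfeld
currents to a Borel subalgebra. Khoroshkin, Pakuliak and Tarasov \cite{KPT}
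proved that the two agree in tensor products of vector representations, and
conjectured that they agree on every weight singular vector. This was
established in \cite{KP,OPS} by an explicit computation of the projection.
The eigenvector property was derived from the projection in \cite{FKPR}.

The projection is defined for any simple Lie algebra $\mathfrak g$, but less is
known outside type $A$. Trace formulae for types $C$ and $D$ appear in
\cite{GR}. For Yangian doubles of the classical series, Liashyk, Pakuliak and
Ragoucy \cite{LPR1,LPR2} recently proved the eigenvector property of the
projection, and remarked that they knew of no trace formula in type $B$. For
simply laced $\mathfrak g$ and tensor products of fundamental modules, Aganagic
and Okounkov \cite{AO} constructed Bethe eigenvectors from stable envelopes.
They also wrote them as partition functions whose boundary state is an
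eigenvector of the Cartan currents. For general $\mathfrak g$, the form of the
eigenvalues and the Bethe equations were obtained in \cite{FH,FJMM2} without a
construction of eigenvectors. For completeness results in type $A$ see, for
example, \cite{TV2,MTV}.

In this paper we treat all simple Lie algebras at once. We give a trace formula
whose boundary states are pure tensors, and prove that it coincides with the
projection on every weight singular vector (Theorem~\ref{T1}). The conjecture of
\cite{KPT} is a special case. We then prove the eigenvector property, for any
diagonal twist and any highest weight module with finite-dimensional weight
spaces (Theorem~\ref{T2}). Under an explicit non-resonance condition on the
twist, we show that admissible solutions of the Bethe equations give nonzero
vectors, and we describe all eigenvectors (Theorem~\ref{T3}). For generic chains
with enough sites of each fundamental type, the admissible solutions alone give
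a basis (Theorem~\ref{T4}). We do not know whether this last statement holds for
shorter chains.

No projection is computed in the proofs. We use instead the twist relating the
two comultiplications \cite{KT,EKP}. The idea of describing a Hamiltonian as
multiplication on a shuffle bimodule modulo twisted commutators is due to
Feigin, Jimbo, Miwa and Mukhin \cite{FJMM1}. They carried it out for the first
Hamiltonian of quantum toroidal $\mathfrak{gl}_1$ in tensor products of Fock
modules, and expected it to apply more widely. Sections 4 and 5 follow their
scheme.

Section 2 collects the known facts that we use. The trace formula is defined and
compared with the projection in Section 3. Section 4 deals with the eigenvector
property, and Sections 5 and 6 with completeness.

\section{Quantum affine algebra $\Uqg$}

\subsection{Two realizations}

Let $\mathfrak g$ be a simple Lie algebra with simple roots $\al_i$ and
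fundamental weights $\omega_i$, where $i\in\Pi=\{1,\dots,{\rm rk}\,\mathfrak g\}$.
Short roots satisfy $(\al,\al)=2$, and $Q_+=\sum_i\ZZ_{\ge0}\al_i$. Fix
$q=e^\hbar$, not a root of unity, and put $q_i=q^{(\al_i,\al_i)/2}$.

Let $U=\Uqg$, with zero central charge and no grading element. It has Chevalley
generators $e_{\pm\al_j}$, $j\in\Pi\cup\{0\}$, and group-like elements $k_\mu$,
where we allow all $\mu\in\mathfrak h^*$. The standard comultiplication is
$$
\Delta(e_{\al_j})=e_{\al_j}\ot1+k_{\al_j}\ot e_{\al_j},\qquad
\Delta(e_{-\al_j})=1\ot e_{-\al_j}+e_{-\al_j}\ot k_{\al_j}^{-1}.
$$
The Borel subalgebra $U_q(\mathfrak b_\pm)$ is generated by the $e_{\pm\al_j}$
and the $k_\mu$. All modules are sums of weight spaces $V[\nu]$, on which $k_\mu$
acts by $q^{(\mu,\nu)}$. Finite-dimensional modules are taken with integral
weights.

The second realization uses the currents $e_i(z)=\sum_m e_i[m]z^{-m}$,
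$f_i(z)=\sum_m f_i[m]z^{-m}$ and
$\psi^\pm_i(z)=k_{\al_i}^{\pm1}\exp\bigl(\sum_{m>0}h_i[\pm m]z^{\mp m}\bigr)$.
Here $e_i[0]=e_{\al_i}$, $f_i[0]=e_{-\al_i}$, and the modes with $\pm m>0$ lie in
$U_q(\mathfrak b_\pm)$. The $\psi_i^\pm(z)$ commute. Among the other relations are
\begin{gather*}
\psi_i^\pm(z)e_j(w)\psi_i^\pm(z)^{-1}=g_{ij}(z,w)e_j(w),\qquad
\psi_i^\pm(z)f_j(w)\psi_i^\pm(z)^{-1}=g_{ij}(z,w)^{-1}f_j(w),\\
[e_i(z),f_j(w)]=\delta_{ij}\,\delta(z/w)\,
\frac{\psi^+_i(z)-\psi^-_i(z)}{q_i-q_i^{-1}},\qquad
g_{ij}(z,w)=\frac{q^{(\al_i,\al_j)}z-w}{z-q^{(\al_i,\al_j)}w}\,.
\end{gather*}
For $m\ne0$ the span of the $h_j[m]$ has a basis $\tilde h_i[m]$ such that
\begin{equation}\label{ht}
[\tilde h_i[m],e_j(z)]=\delta_{ij}z^me_j(z),\qquad
[\tilde h_i[m],f_j(z)]=-\delta_{ij}z^mf_j(z).
\end{equation}
For the Drinfeld comultiplication the $\psi^\pm_i(z)$ are group-like, and
$$
\DD e_i(z)=e_i(z)\ot1+\psi_i^-(z)\ot e_i(z),\qquad
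\DD f_i(z)=1\ot f_i(z)+f_i(z)\ot\psi^+_i(z).
$$
We write $\Delta_n$ and $\DD_n$ for the iterated maps with $n$ tensor factors.
Besides the weight, $U$ is graded by the {\it degree} (the mode number) and by the
{\it height}, for which $e_{\pm\al_j}$ has height $\pm1$. Identities between
infinite sums are understood componentwise in the heights of the tensor factors.

\subsection{The pairing and the twist}

Let $U_e$ and $U_f$ be generated by the modes of the $e_i(z)$ and of the $f_i(z)$
respectively. Put $U_e^\pm=U_e\cap U_q(\mathfrak b_\pm)$ and
$U_f^\pm=U_f\cap U_q(\mathfrak b_\pm)$. Let $H$ be generated by the $k_\mu$ and the
$h_i[-m]$, $m>0$. We rely on four known facts. For the first three see
\cite[Sections 2, 3]{EKP} and \cite{KT,B,Da}; for the fourth see \cite{B} and
\cite[Section 1]{BK}.

\medskip\noindent
{\bf (F1)} The multiplication maps $U_e^\pm\ot U_e^\mp\to U_e$ and
$U_f^-\ot U_f^+\to U_f$ are bijective. The algebra $U_e^+$ is generated by the
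$e_i[m]$, $m\ge0$.

\medskip\noindent
{\bf (F2)} There is a pairing $U_eH\times U_f\to\CC$, of weight and degree zero,
such that $\<1,1\>=1$, $\<xh,y\>=\varepsilon(h)\<x,y\>$ for $h\in H$, and
$$
\<x,yy'\>=\<\DD x,y\ot y'\>,\qquad
\<e_i(z),f_j(w)\>=\frac{\delta_{ij}\,\delta(z/w)}{q_i-q_i^{-1}}\,.
$$
It is non-degenerate on $U_e^\pm\times U_f^\mp$, and
$\<x_+x_-,y_-y_+\>=\<x_+,y_-\>\<x_-,y_+\>$ for $x_\pm\in U_e^\pm$,
$y_\pm\in U_f^\pm$.

\medskip\noindent
{\bf (F3)} Let $\cF\in U_f^+\hat\ot\,U_e^-$ and $\cJ\in U_f^-\hat\ot\,U_e^+$ be the
canonical tensors of this pairing. Put
$\cK=\cK_0\exp\bigl(\sum_{i,\,m>0}h_i[m]\ot\tilde h_i[-m]\bigr)$, where $\cK_0$
acts by $q^{(\mu,\nu)}$ on vectors of weights $(\mu,\nu)$. Then
\begin{equation}\label{twist}
\DD(x)=\cJ\Delta(x)\cJ^{-1},\qquad
\Delta(x)\,\cF\cK=\cF\cK\,\DD(x)^{21}.
\end{equation}
The universal $R$-matrix $\cR=\cF\cK\cJ^{21}$ satisfies
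$(\id\ot\Delta)\cR=\cR^{12}\cR^{13}$ and $(\Delta\ot\id)\cR=\cR^{23}\cR^{13}$.

\medskip\noindent
{\bf (F4)} Filter $U$ by {\it length}, the number of letters $e_{\pm\al_j}$ in a
word. For positive roots $\al$ and $m\in\ZZ$ there are root vectors
$E_{\al,m}\in U_e$ of weight $\al$ and degree $m$. If $m\ge0$, then $E_{\al,m}$ is
a polynomial in the $e_{\al_j}$. If $m<0$, then $k_\al E_{\al,m}$ is a polynomial
in the $e_{-\al_j}$. Ordered monomials in the root vectors form a basis of $U_e$
compatible with the filtration, and their lengths are the sums of the lengths of
the factors. They can be listed in a sequence of non-decreasing length so that
permuting the factors of a monomial multiplies it by a power of $q$, modulo
earlier monomials.

\medskip
The first formula in \eqref{twist}, together with \eqref{ht}, gives
\begin{equation}\label{coideal}
\Delta(U_e)\subset U\ot U_e,\qquad
\Delta(\tilde h_i[m])-1\ot\tilde h_i[m]\in U\ot U_e .
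\end{equation}

\subsection{The projection and the weight function}

The projection $P:U_f\to U_f^+$ is defined by $P(y_-y_+)=\varepsilon(y_-)y_+$.
A vector $v$ of weight $\lambda$ in a $U_q(\mathfrak b_+)$-module $V$ is a
{\it weight singular vector} if $e_i[m]v=0$ for $m\ge0$ and
$\psi_i^+(z)v=\Lambda_i(z)v$ for scalar series $\Lambda_i$. For a sequence of
colours $I=(i_1,\dots,i_n)\in\Pi^n$ put $f_I(t)=f_{i_1}(t_1)\cdots f_{i_n}(t_n)$.
The weight function of \cite{EKP} is $P(f_I(t))v$.

Set $\Omega=\cF(v\ot1)\in V\hat\ot\,U_e^-$, and define $K$ by $\cK(v\ot1)=v\ot K$.
From (F1)--(F3) and \eqref{ht} we get
\begin{equation}\label{Om}
\begin{gathered}
P(y)v=\<\Omega,y\>,\qquad \cR(v\ot1)=\Omega K,\\
Ke_i(z)K^{-1}=\Lambda_i(z)e_i(z),\qquad \DD K=K\ot K.
\end{gathered}
\end{equation}

We also need the component of $\DD_n\bigl(e_{j_1}(z_1)\cdots e_{j_n}(z_n)\bigr)$ of
weights $(\al_{i_1},\dots,\al_{i_n})$. After the Cartan currents are moved to the
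right, it equals
\begin{equation}\label{comp}
\sum_\sigma\prod_{\substack{a<b\\ \sigma(b)<\sigma(a)}}
g_{i_bi_a}(z_{\sigma(b)},z_{\sigma(a)})\
\bigotimes_{a=1}^n\Bigl(e_{i_a}(z_{\sigma(a)})
\prod_{b>a}\psi^-_{i_b}(z_{\sigma(b)})\Bigr).
\end{equation}
The sum is over $\sigma\in S_n$ with $j_{\sigma(a)}=i_a$ for all $a$, and each $g$
is expanded in powers of its first argument.

\section{$L$-operators and the trace formula}

\subsection{A construction for any $\mathfrak g$}

For a finite-dimensional module $W$, let $W(u)$ be the module in which an element
$x$ of degree $m$ acts as $u^mx$. Evaluating the second factor of $\cR$ in $W(u)$
gives the $L$-operator $L_W(u)$, a power series in $u^{-1}$. Let $V_i$ be the
fundamental module, whose highest vector has $\Lambda_i(z)=(q_iz-q_i^{-1})/(z-1)$
and $\Lambda_j=1$ for $j\ne i$.

Fix $I$ and finite-dimensional modules $W_1,\dots,W_n$. Consider sequences
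$(\mu_a)$ in which $\mu_a$ is a weight of $W_a$. Write $(\nu_a)\succeq(\mu_a)$ if
$\sum_{a\le k}(\nu_a-\mu_a)$ lies in $Q_+$ for all $k$ and vanishes for $k=n$.
We call weight vectors $\xi_a,\eta_a\in W_a$ {\it boundary vectors} for $I$ if
\begin{itemize}
\item[(a)] each of them spans a one-dimensional weight space, and
$e_{i_a}[m]\xi_a=\eta_a$ for all $m$;
\item[(b)] the weight sequences of $\xi=\xi_1\ot\dots\ot\xi_n$ and of
$\eta=\eta_1\ot\dots\ot\eta_n$ are maximal for $\succeq$.
\end{itemize}
If (a) holds for $m=0$, then \eqref{ht} gives $e_{i_a}[m]\xi_a=c^m\eta_a$ with
$c\ne0$. So (a) holds in full after $W_a$ is replaced by $W_a(c^{-1})$.

Call the vertices of the Dynkin diagram even or odd, so that adjacent vertices
have different parity.

\begin{proposition}\label{exist}
Suppose that the even colours precede the odd ones in $I$. For even $i_a$ take
$W_a=V_{i_a}$, and let $\eta_a$ be its highest vector. For odd $i_a$ take
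$W_a=V_{i_a}^*$, and let $\xi_a$ be its lowest vector. After shifts of the $W_a$,
this defines boundary vectors.
\end{proposition}

\pf The weights $\pm\omega_i$ and $\pm(\omega_i-\al_i)$ are extremal, which gives
(a). Let $i_1,\dots,i_k$ be the even colours, and let $(\nu_a)$ dominate the weight
sequence of $\xi$. Then $\sum_{a>k}(\nu_a+\omega_{i_a})\in-Q_+$, while each summand
lies in $Q_+$. Hence $\nu_a=-\omega_{i_a}$ for $a>k$.

For $a\le k$ write $\nu_a=\omega_{i_a}-\gamma_a$. Then
$\sum\gamma_a=\sum_{a\le k}\al_{i_a}$, so $\gamma_a=\sum_jc_j\al_j$ involves only
even simple roots, and these are mutually orthogonal. The $j$-th simple reflection,
applied to $\nu_a$, replaces $c_j$ by $\delta_{ji_a}-c_j$, which must be
non-negative. Thus $\gamma_a$ is $0$ or $\al_{i_a}$, and the value of the sum forces
$\gamma_a=\al_{i_a}$. The argument for $\eta$ is the same with the order and the
signs reversed. \qed

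In $W_1(t_1)\ot\dots\ot W_n(t_n)$ let $L^{(a)}(t_a)$ be $L_{W_a}(t_a)$ acting in
the $a$-th factor. Put
$$
R^{(ab)}=(\cR^{ba})^{-1},\qquad
\bR=\bigl(R^{(12)}\cdots R^{(1n)}\bigr)\bigl(R^{(23)}\cdots R^{(2n)}\bigr)
\cdots R^{(n-1,n)} .
$$
All series in this section are power series in $t_2/t_1,\dots,t_n/t_{n-1},1/t_n$.
Let $\<\xi|$ and $\<\eta|$ be the weight covectors dual to $\xi$ and $\eta$, and set
\begin{equation}\label{BB}
\mathbb B_I(t)=\frac{\<\eta|\,L^{(1)}(t_1)\cdots L^{(n)}(t_n)\,\bR\,|\xi\>}
{\<\xi|\,\bR\,|\xi\>}\,.
\end{equation}
The numerator is the trace of the monodromy against the product of the matrix
units $|\xi_a\>\<\eta_a|$. Scalar factors in the $R^{(ab)}$ cancel, so for
irreducible $W_a$ the usual trigonometric $R$-matrices may be used.

\subsection{Comparison with the projection}

Define scalar series $\ell_a$ and $\Psi_{ab}$ by
$\<\xi_a|L_{W_a}(u)|\xi_a\>v=\ell_a(u)v$ and
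$\psi^-_{i_b}(z)\xi_a=\Psi_{ab}(z)\xi_a$. By \eqref{Om}, $\ell_a(u)$ is the
eigenvalue of $K$ on $\xi_a\in W_a(u)$.

\begin{theorem}\label{T1}
For any simple $\mathfrak g$, any boundary vectors and any weight singular
vector $v$,
\begin{equation}\label{main}
\mathbb B_I(t)\,v=\prod_{a}(q_{i_a}-q_{i_a}^{-1})\,\ell_a(t_a)
\prod_{a<b}\Psi_{ab}(t_b/t_a)\cdot
P\bigl(f_{i_1}(t_1)\cdots f_{i_n}(t_n)\bigr)v .
\end{equation}
\end{theorem}

Reordering the currents changes the projection by an explicit scalar, see
\eqref{hat} below. So Proposition~\ref{exist} provides a trace formula for every
weight function.

To recover the setting of \cite{KPT}, take $i_1\le\dots\le i_n$ and $W_a=\CC^N$,
and let $\eta_a,\xi_a$ be the coordinate vectors with numbers $i_a,i_a+1$.
Weight sequences with equal sums differ by a permutation, so (b) holds. The
$L$-operator of $\Uqgln$ is $L_{\CC^N}$ times a central series. In the variables
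of \cite{KPT}, which are shifted by powers of $q$, we have
$$
\<\xi|\bR|\xi\>=\prod_{\substack{a<b\\ i_a=i_b}}\frac{q^{-1}t_a-qt_b}{t_a-t_b},
\qquad
\Psi_{ab}=\frac{qt_a-q^{-1}t_b}{t_a-t_b},\quad
\frac{q^{-1}t_a-qt_b}{t_a-t_b},\quad 1
$$
for $i_b=i_a$, $i_b=i_a+1$, $i_b>i_a+1$ respectively. After the order of the
currents is reversed, \eqref{main} is the Conjecture of \cite[Section 5]{KPT}.

The theorem rests on the following lemma. Put $\cJ_1=1$ and
$\cJ_n=(1\ot\cJ_{n-1})\,(\id\ot\Delta_{n-1})(\cJ)$. By \eqref{twist} and induction,
$\DD_n(x)=\cJ_n\Delta_n(x)\cJ_n^{-1}$.

\begin{lemma}\label{tri}
We have $\<\eta|\cJ_n=\<\eta|$ and $\cJ_n\bR|\xi\>=\<\xi|\bR|\xi\>\,|\xi\>$.
The series $\<\xi|\bR|\xi\>$ is invertible.
\end{lemma}

\pf We have $\cJ_n=(\id\ot\DD_{n-1})(\cJ)\,(1\ot\cJ_{n-1})$. The terms of the first
factor have weights $(-\sum\gamma_b,\gamma_2,\dots,\gamma_n)$ with $\gamma_b\in Q_+$.
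By induction, $\cJ_n-1$ strictly lowers weight sequences. Hence (b) gives
$\<\eta|\cJ_n=\<\eta|$ and $\<\xi|\cJ_n=\<\xi|$.

Write $\bR=\bR_n$. By (F3),
$\bR_n=(\id\ot\Delta_{n-1})(\cR^{21})^{-1}(1\ot\bR_{n-1})$ and
$\cJ(\cR^{21})^{-1}=(\cF^{21}\cK^{21})^{-1}$. Therefore
$$
\cJ_n\bR_n=(\id\ot\DD_{n-1})(\cF^{21}\cK^{21})^{-1}\,(1\ot\cJ_{n-1}\bR_{n-1}).
$$
Here the terms of the first factor have weights
$(\sum\gamma_b,-\gamma_2,\dots,-\gamma_n)$. By induction, $\cJ_n\bR$ equals
$\prod_{a<b}(\cK^{ba})^{-1}$ plus terms that strictly raise weight sequences.
By (a) and (b), $\cJ_n\bR|\xi\>=c|\xi\>$ with $c$ invertible. Applying $\<\xi|$
gives $c=\<\xi|\bR|\xi\>$. \qed

\noindent{\it Proof of Theorem \ref{T1}.}\enspace By (F3) and \eqref{Om},
$$
L^{(1)}(t_1)\cdots L^{(n)}(t_n)\,v=(\id\ot\Delta_n)(\Omega K)
=\cJ_n^{-1}\,(\id\ot\DD_n)(\Omega)\,K^{\ot n}\,\cJ_n .
$$
Lemma~\ref{tri} now gives
$\mathbb B_I(t)v=\prod_a\ell_a(t_a)\,\<\eta|(\id\ot\DD_n)(\Omega)|\xi\>$.
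Since $P(f_I(t))v=\<\Omega,f_I(t)\>$, it remains to show that for $x\in U_e$
$$
\<\eta|\DD_n(x)|\xi\>=\prod_a(q_{i_a}-q_{i_a}^{-1})
\prod_{a<b}\Psi_{ab}(t_b/t_a)\,\<x,f_I(t)\> .
$$
Both sides are computed from \eqref{comp}. In the $a$-th factor, the pairing
replaces $e_{i_a}(z)$ by $\delta(z/t_a)/(q_{i_a}-q_{i_a}^{-1})$ and
$\psi^-_{i_b}(z)$ by $1$. The matrix element replaces them by $\delta(z/t_a)$ and
$\Psi_{ab}(z/t_a)$. The delta functions set $z_{\sigma(b)}=t_b$, so every term
acquires the stated factor. \qed

\section{Bethe equations and transfer matrices}

From now on $V$ is a $U$-module with finite-dimensional weight spaces. It is
generated by a vector $v$ of weight $\lambda$ that is killed by all $e_i[m]$ and is
an eigenvector of the $\psi_i^\pm(z)$. We write $V^*$ for the restricted dual.

The operators $f_i[m]:V[\mu]\to V[\mu-\al_i]$ span a finite-dimensional space. By
\eqref{ht}, the shift $m\mapsto m+1$ is an invertible linear map of this space. So
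the operators with $m>0$ span it, and $V=U_f^+v$. For the same reason there are
polynomials $p_i$ with $p_i(0)=1$ and $p_i(z)f_i(z)v=0$; we take them of least
degree. Applying $e_i[0]$ gives $p_i(z)\bigl(\psi^+_i(z)-\psi^-_i(z)\bigr)v=0$,
so $r_i=p_i\Lambda_i$ is a polynomial.

\subsection{The polynomial weight function}

Let $\beta=\sum_a\al_{i_a}=\sum_in_i\al_i$. Let $\cO_\beta$ be the ring of Laurent
polynomials in $t_1,\dots,t_n$ that are symmetric in the variables of each colour.
It is generated by the sums $s_{i,m}=\sum_{i_a=i}t_a^m$, $m\ne0$. Put
$$
\zeta_{ab}=\begin{cases}
(q_{i_a}^2t_a-t_b)/(t_a-t_b),& i_a=i_b,\\
{\rm sgn}(i_b-i_a)\,(q^{(\al_{i_a},\al_{i_b})}t_a-t_b),& (\al_{i_a},\al_{i_b})<0,\\
1,&\text{otherwise,}
\end{cases}
$$
so that $\zeta_{ab}/\zeta_{ba}=g_{i_ai_b}(t_a,t_b)$. For $x\in U_e[\beta]$ set
\begin{equation}\label{hat}
x(t)=\prod_a(q_{i_a}-q_{i_a}^{-1})\prod_{a<b}\zeta_{ab}\cdot\<x,f_I(t)\> .
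\end{equation}
By \eqref{comp}, the element $e_{j_1}[m_1]\cdots e_{j_n}[m_n]$ gives
$\sum_\sigma\prod_at_a^{m_{\sigma(a)}}\prod_{\sigma(a)<\sigma(b)}\zeta_{ab}$.
Hence $x(t)$ lies in $\cO_\beta$ and does not depend on the ordering of the
variables. The map $x\mapsto x(t)$ is injective by (F2), and
${\rm ad}\,\tilde h_i[m]$ becomes multiplication by $s_{i,m}$. We thus identify
$U_e[\beta]$ with an ideal of $\cO_\beta$; this is the shuffle realization of
\cite{E}. We write $*$ for the product of $U_e$ where it could be confused with the
pointwise product. For $x\in U_e[\gamma]$,
$$
(x*y)(t)=\sum_Ax(t_A)\,y(t_{\bar A})\prod_{a\in A,\ b\in\bar A}\zeta_{ab}.
$$
Here $A$ runs over the subsets with $\sum_{a\in A}\al_{i_a}=\gamma$, and $\bar A$ is
the complement.

Let $\pi$ and $\rho$ be the algebra endomorphisms of $U_e$ that multiply $x(t)$ by
$\prod_ap_{i_a}(t_a)$ and by $\prod_ar_{i_a}(t_a)$. Put $\w=(\id\ot\pi)\Omega$.
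Its component of weight $\beta$ in the second factor is
$$
\w_\beta(t)=\prod_a(q_{i_a}-q_{i_a}^{-1})\,p_{i_a}(t_a)\prod_{a<b}\zeta_{ab}
\cdot P(f_I(t))\,v .
$$
By Theorem~\ref{T1} this is the trace formula in another normalization.

\begin{proposition}\label{poly}
The series $\w_\beta$ is a finite sum and lies in $V[\lambda-\beta]\ot U_e^+$.
In particular, $\w_\beta(t)$ is a polynomial.
\end{proposition}

\pf Define $\pi$ on $U_f$ by $f_i(z)\mapsto p_i(z)f_i(z)$, so that
$\<\pi(x),y\>=\<x,\pi(y)\>$. By \eqref{ht}, on both $U_e$ and $U_f$ the map $\pi$ is
the exponential of a series in the derivations ${\rm ad}\,\tilde h_i[m]$, $m>0$.
So it preserves $U_e^+$ and $U_f^+$. For $y_\pm\in U_f^\pm$ we obtain
$$
\<\w,y_-y_+\>=P(\pi(y_-))\,\pi(y_+)v=\varepsilon(y_+)P(\pi(y_-))v .
$$
By (F1) and (F2), every homogeneous component of $\w_\beta$ lies in $V\ot U_e^+$,
and so has non-negative degree. The degrees are also bounded above, since those of
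$\Omega$ are non-positive. \qed

\subsection{The eigenvector property}

A {\it twist parameter}, or simply a twist, is a character $\mu\mapsto\kappa^\mu$
of the weight lattice. It acts diagonally in each finite-dimensional module $W$.
Put $\kappa_i=\kappa^{\al_i}$ and
$$
T_W(u)=\tr_W\bigl(\kappa L_W(u)\bigr),\qquad
\chi_W(u;t)=\tr_{W(u)}\Bigl(\kappa K\prod_a\psi^-_{i_a}(t_a)\Bigr)
\in\cO_\beta[[u^{-1}]] .
$$
The first series is the transfer matrix. The second is a specialization of the
$q$-character of $W$ \cite{FR}. For a subset $A\subset\{1,\dots,n\}$ put
$$
B_A(t)=\prod_{a\in A}\Bigl(p_{i_a}(t_a)\prod_{b\in\bar A}\zeta_{ab}\Bigr)
-\prod_{a\in A}\Bigl(\kappa_{i_a}r_{i_a}(t_a)\prod_{b\in\bar A}\zeta_{ba}\Bigr),
$$
and $B_a=B_{\{a\}}$. The equations $B_a(t)=0$ are the Bethe equations
$$
\kappa_{i_a}\Lambda_{i_a}(t_a)=\prod_{b\ne a}
\frac{q^{(\al_{i_a},\al_{i_b})}t_a-t_b}{t_a-q^{(\al_{i_a},\al_{i_b})}t_b},
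\qquad a=1,\dots,n,
$$
with denominators cleared.

\begin{theorem}\label{T2}
Let $t\in(\CC^\times)^n$ have distinct coordinates in each colour, and let
$B_a(t)=0$ for all $a$. Then for every finite-dimensional $W$
$$
T_W(u)\,\w_\beta(t)=\chi_W(u;t)\,\w_\beta(t).
$$
\end{theorem}

We will deduce this from an off-shell identity. For $\phi\in V^*$ put
$\Omega_\phi=(\phi\ot\id)\Omega$ and $\w_\phi=\pi(\Omega_\phi)$. Let
$\cM=\bigoplus_\beta\cM_\beta\subset U_e$ be the span of all $\pi(x)*\w_\phi$,
$x\in U_e$. It contains $\pi(U_e)$, because $\w_0=v\ot1$. Let
$\cN=\bigoplus_\beta\cN_\beta$ be the span of the twisted commutators
\begin{equation}\label{comm}
[x,M]_\kappa=\pi(x)*M-\kappa^\gamma M*\rho(x)
=\sum_Ax(t_A)M(t_{\bar A})B_A(t),
\end{equation}
where $x\in U_e[\gamma]$ and $M\in\cM$.

\begin{proposition}\label{off}
We have $T_W(u)\,\w_\beta\equiv\chi_W(u;t)\,\w_\beta$ modulo
$(V\ot\cN_\beta)[[u^{-1}]]$.
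\end{proposition}

The proof needs some closure properties of $\cM$.

\begin{lemma}\label{bimod}
We have $\cM*\rho(U_e)\subset\cM$. The spaces $\cN_\beta\subset\cM_\beta$ are ideals
of $\cO_\beta$, and $\cN$ is spanned by the elements $[e_i[m],M]_\kappa$.
\end{lemma}

\pf Apply the second formula of \eqref{twist} to $v\ot1$. For $x\in U_e$ we have
$\DD(x)^{21}(v\ot1)=v\ot x$, so $\Delta(x)\Omega=\Omega\,KxK^{-1}$. By
\eqref{coideal}, $\Delta(x)=\sum x'\ot x''$ with $x''\in U_e$. Applying
$\phi\ot\pi$ and using \eqref{Om}, we get
\begin{equation}\label{exch}
\w_\phi*\rho(x)=\sum\pi(x'')*\w_{\phi\circ x'} .
\end{equation}
This proves the first claim, and hence $\cN\subset\cM$.

Now take $h=\tilde h_i[m]$, with $hv=cv$. The same formula gives
$\Delta(h)\Omega=\Omega\,(c+1\ot h)$. Write $\Delta(h)-1\ot h=\sum h'\ot h''$ with
$h''\in U_e$. Then
\begin{equation}\label{cart}
s_{i,m}\,\w_\phi=c\,\w_\phi-\sum\pi(h'')*\w_{\phi\circ h'} .
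\end{equation}
Multiplication by $s_{i,m}$ is a derivation of $*$ that commutes with $\pi$ and
$\rho$. So it preserves $\cM$ and $\cN$. The last claim follows from
$[x*y,M]_\kappa=[x,\pi(y)*M]_\kappa+\kappa^\gamma[y,M*\rho(x)]_\kappa$, where
$x\in U_e[\gamma]$. \qed

\noindent{\it Proof of Proposition \ref{off}.}\enspace
Apply $(\id\ot\Delta)\cR=\cR^{12}\cR^{13}$ to $v\ot1\ot1$. By \eqref{twist} and
\eqref{Om},
$$
\cR^{12}\,\Omega^{13}K^{(3)}
=(\cJ^{23})^{-1}\,(\id\ot\DD)(\Omega)\,K^{(2)}K^{(3)}\,\cJ^{23}.
$$
In every series here the heights $d_2,d_3$ of the last two factors satisfy
$d_2\le0$ and $d_2+d_3\le0$, so the products are defined. Cancel $K^{(3)}$ on the
right and apply $\pi$ to the third factor. With $\cJ_\pi=(\id\ot\pi)\cJ$ and
$\cJ_\rho=(\id\ot\rho)\cJ$, the result is
\begin{equation}\label{key}
(\id\ot\id\ot\pi)(\id\ot\DD)(\Omega)\;K^{(2)}
=\cJ_\pi^{23}\,\cR^{12}\,\w^{13}\,(\cJ_\rho^{23})^{-1}.
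\end{equation}
Fix the weight in $V$ and the height of the second factor. By
Proposition~\ref{poly} and Lemma~\ref{bimod}, the right hand side is then a finite
sum with third factors in $\cM$.

Evaluate the second factor in $W(u)$ and apply $\tr_W(\kappa\,\cdot)$. Let $y\ot x$
be a term of $\cJ$ of weights $(-\gamma,\gamma)$. For $X\in{\rm End}\,W$ and
$M\in\cM$,
$$
\tr(\kappa yX)\,\pi(x)*M=\kappa^{-\gamma}\,\tr(\kappa Xy)\,\pi(x)*M
\equiv\tr(\kappa Xy)\,M*\rho(x)\pmod{\cN}.
$$
So under the trace $\cJ_\pi$ on the left can be replaced by $\cJ_\rho$ on the right,
where it cancels. The right hand side of \eqref{key} thus gives $T_W(u)\w$ modulo
$V\ot\cN$.

On the left hand side only terms of weight zero in $W$ contribute to the trace. For
$x\in U_e[\beta]$, this part of $\DD x$ is $\prod_a\psi^-_{i_a}(t_a)\ot x(t)$.
Hence the left hand side gives $\sum_\beta\chi_W(u;t)\w_\beta$. \qed

\noindent{\it Proof of Theorem \ref{T2}.}\enspace
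By \eqref{comm} and the last claim of Lemma~\ref{bimod}, every element of
$\cN_\beta$ vanishes at $t$. Now apply Proposition~\ref{off}. \qed

\section{A description of all eigenvectors}

Call $\kappa$ {\it non-resonant} if $\kappa^\al q^{\pm(\lambda,\al)}\notin q^\ZZ$ for
all positive roots $\al$. For finite-dimensional $V$ this means
$\kappa^\al\notin q^\ZZ$. Call $t\in(\CC^\times)^n$ {\it admissible} if its
coordinates of each colour are distinct, all $p_{i_a}(t_a)\ne0$, and all
$\zeta_{ab}\ne0$. Points are considered up to permutations within colours, and
$\mathfrak m_t\subset\cO_\beta$ is the maximal ideal of $t$. Let $\Sigma(\kappa)$ be
the support of the $\cO_\beta$-module $\cM_\beta/\cN_\beta$.

\begin{theorem}\label{T3}
Let $\kappa$ be non-resonant.
\begin{itemize}
\item[(i)] The map $\phi\mapsto\w_\phi$ induces an isomorphism
$V[\lambda-\beta]^*\to\cM_\beta/\cN_\beta$. It identifies the algebra generated by
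the coefficients of all $T_W(u)$ with the image of $\cO_\beta$.
\item[(ii)] The map $t\mapsto(\chi_W(u;t))_W$ is a bijection from $\Sigma(\kappa)$ to
the joint spectrum in $V[\lambda-\beta]$. The eigenspace at $t$ consists of the
vectors $(\id\ot\tau)\w_\beta$, where $\tau$ is a functional on $\cM_\beta$ vanishing
on $\cN_\beta+\mathfrak m_t\cM_\beta$. Each $t\in\Sigma(\kappa)$ satisfies the Bethe
equations in the symmetric form $\sum_{i_a=i}t_a^mB_a(t)=0$, $i\in\Pi$, $m\in\ZZ$.
\item[(iii)] Every admissible solution $t$ of the Bethe equations is isolated and
lies in $\Sigma(\kappa)$. The vector $\w_\beta(t)$ is nonzero and spans its
eigenspace. The dimension of the generalized eigenspace equals the multiplicity of
the solution.
\end{itemize}
\end{theorem}

Neither non-resonance nor admissibility can be omitted. Take
$\mathfrak g=\mathfrak{sl}_2$ and $V=V_1$. For $n=1$ and $\kappa_1=q^{\pm1}$, the
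Bethe equation $\kappa_1(qt-q^{-1})=t-1$ has no root in $\CC^\times$. For $n=2$ the
weight space is zero, yet the point $(1,q^{-2})$ satisfies $B_1=B_2=0$ for every
$\kappa$.

The theorem follows from three statements, which are proved in the subsections
below.

\begin{proposition}\label{split}
For non-resonant $\kappa$, the map $V[\lambda-\beta]^*\to\cM_\beta/\cN_\beta$ is
bijective. The preimage of the class of a fixed $M\in\cM_\beta$ is a rational
function of the $\kappa_i$, regular at the origin.
\end{proposition}

\begin{lemma}\label{ann}
For any $\gamma$ and any $G\in\cO_\gamma$, the element
$\sum_AG(t_A)B_A(t)$ of $\cO_\beta$ annihilates $\cM_\beta/\cN_\beta$. The sum is
over the subsets of weight $\gamma$.
\end{lemma}

\begin{lemma}\label{gen}
For non-resonant $\kappa$, the algebra generated by the coefficients of all
$\chi_W(u;t)$ contains every $s_{i,m}$ with $m>0$.
\end{lemma}

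\noindent{\it Proof of Theorem \ref{T3}.}\enspace
By Propositions \ref{split} and \ref{off}, the transpose of $T_W(u)$ is
multiplication by $\chi_W(u;t)$ on $\cM_\beta/\cN_\beta$. By Lemma~\ref{gen}, these
operators generate the image of the polynomial part of $\cO_\beta$. This is the
whole image, since the inverse of a matrix is a polynomial in it. We have proved
(i). Part (ii) follows by duality and from Lemma~\ref{ann} with $\gamma=\al_i$.

For (iii), let $t^0$ be an admissible solution. Choose polynomials $G_a$ equal to $1$
at $t^0_a$ and to $0$ at the other coordinates of the same colour, and regard $G_a$
as an element of $U_e[\al_{i_a}]$. The value of
$\pi(G_1*\dots*G_n)\in\cM_\beta$ at $t^0$ is
$\prod_ap_{i_a}(t^0_a)\prod_{a<b}\zeta_{ab}\ne0$. In the same way, some
$M_a\in\cM_{\beta-\al_{i_a}}$ is nonzero at $t^0$ with $t^0_a$ removed.

By \eqref{comm}, $[G_a,M_a]_\kappa=\sum_bC_{ab}(t)B_b(t)$, where the matrix $C(t^0)$
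is diagonal and invertible. Together with Lemma~\ref{bimod}, this shows that the
completion of $\cM_\beta/\cN_\beta$ at $t^0$ is
$$
\CC[[t-t^0]]/(B_1,\dots,B_n).
$$
This local ring is finite-dimensional by (i). Up to a scalar, its only nonzero
functional that kills the maximal ideal is evaluation at $t^0$. So (iii) follows
from (i) and (ii). \qed

\subsection{Proof of Proposition \ref{split}}

\begin{lemma}\label{free}
The map $U_e\ot V^*\to\cM$, $x\ot\phi\mapsto\pi(x)*\w_\phi$, is bijective.
\end{lemma}

\pf Let $x^+_k$ and $x^-_l$ be homogeneous bases of $U_e^+$ and $U_e^-$. Suppose that
$\sum_{k,l}\pi(x_k^+x_l^-\Omega_{\phi_{kl}})=0$. Since $\cO_\beta$ is a domain, $\pi$
is injective on series whose degrees are bounded above. So
$\sum_{k,l}x_k^+x_l^-\Omega_{\phi_{kl}}=0$. The components of $\Omega_\phi$ lie in
$U_e^-$, and (F1) gives $\sum_lx_l^-\Omega_{\phi_{kl}}=0$ for each $k$. Hence
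$\sum_l\pi(x_l^-)*\w_{\phi_{kl}}=0$.

Now apply $\pi^{-1}$, expanded in {\it increasing} degrees. By
Proposition~\ref{poly} and its proof, the components of $\pi^{-1}(\w_\phi)$ lie in
$U_e^+$. Using (F1) in the other order, we get $\w_{\phi_{kl}}=0$. Then
$\Omega_{\phi_{kl}}=0$, so $\phi_{kl}$ vanishes on $U_f^+v=V$. \qed

Regard the $\kappa_i$ as variables. Let $\mathcal A\subset\CC[[\kappa_i]]$ be the
polynomial ring in the $\kappa_i$ with all the elements
$1-\kappa^\al q^{m\pm(\lambda,\al)}$ inverted, where $\al$ is a positive root and
$m\in\ZZ$.

We first show that every $M\in\cM$ is congruent to some $\w_\phi$, with
$\phi\in V^*\ot\mathcal A$, modulo the $\mathcal A$-span of twisted commutators.
Let $Ey$ be a monomial of (F4) whose first factor $E$ has weight $\al$, and let
$\phi$ be a weight covector. By (F4) and \eqref{coideal}, $\Delta(E)$ is
$k_\al^{\pm1}\ot E$ plus terms whose second factor lies in $U_e$ and has smaller
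length. So \eqref{exch} and (F4) give, for some $m\in\ZZ$,
$$
\pi(Ey)*\w_\phi\equiv\kappa^\al\,\pi(y)*\w_\phi*\rho(E)
=\kappa^\al q^{m\pm(\lambda,\al)}\,\pi(Ey)*\w_\phi+\dots
$$
The dots stand for terms $\pi(x)*\w_{\phi'}$ in which $x$ is an earlier monomial.
We solve for $\pi(Ey)*\w_\phi$ and conclude by induction.

Next define a linear map $\theta:\cM_\beta\to V[\lambda-\beta]^*[[\kappa_i]]$ by
$$
\theta(\w_\phi)=\phi,\qquad
\theta(\pi(x)*\w_\phi)=\kappa^\gamma\,\theta(\w_\phi*\rho(x))
\quad\text{for } x\in U_e[\gamma],\ \gamma\ne0 .
$$
By Lemma~\ref{free} this determines $\theta$ order by order in the $\kappa_i$. By
construction $\theta$ kills every $[x,\w_\phi]_\kappa$. The identity at the end of
the proof of Lemma~\ref{bimod} therefore gives
$$
\theta\bigl([x,\pi(y)*\w_\phi]_\kappa\bigr)
=-\kappa^\gamma\,\theta\bigl([y,\w_\phi*\rho(x)]_\kappa\bigr),
\qquad x\in U_e[\gamma].
$$
Twisted commutators with $\gamma=0$ are zero. So if $\theta$ vanishes to order $k$ on
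all twisted commutators, then it vanishes on them to order $k+1$. Hence it kills
them all.

The covector found in the first step must therefore be $\theta(M)$. Thus $\theta$
takes values in $V^*\ot\mathcal A$ and can be specialized at any non-resonant
$\kappa$. There it gives the inverse of $\phi\mapsto\w_\phi$. \qed

\subsection{Proof of Lemma \ref{ann}}

Split the variables as $(t',t'')$, where $t'$ has weight $\gamma$. We claim that
$\cM_\beta$ lies in the ideal $U_e[\gamma]\ot\cM_{\beta-\gamma}$ of
$\cO_\gamma\ot\cO_{\beta-\gamma}$.

Let $M=\pi(x\Omega_\phi)$. By \eqref{key}, the part of $(\id\ot\pi)\DD(\Omega_\phi)$
with a given height of the first factor is a finite sum with second factors in $\cM$.
The same then holds for $(\id\ot\pi)\DD(x\Omega_\phi)$. Pair its first factor with the
product of currents in the variables $t'$, and normalize as in \eqref{hat}. By (F2),
the result is the expansion for large $t'$ of
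$$
M(t',t'')\Big/\prod_{t_a\in t'}\Bigl(p_{i_a}(t_a)\prod_{t_b\in t''}\zeta_{ab}\Bigr).
$$
Its components of fixed degree in $t'$ thus lie in
$U_e[\gamma]\ot\cM_{\beta-\gamma}$. The expansion of the denominator has coefficients
in $\cO_\gamma\ot\cO_{\beta-\gamma}$, and multiplying by it proves the claim.

Write $M(t',t'')=\sum_kx_k(t')M_k(t'')$ accordingly. By \eqref{comm},
$$
M\cdot\sum_AG(t_A)B_A=\sum_k\,[Gx_k,M_k]_\kappa\in\cN_\beta .
$$
\qed

\subsection{Proof of Lemma \ref{gen}}

Put $\tilde\kappa^\mu=\kappa^\mu q^{(\lambda-\beta,\mu)}$. The coefficient of $u^{-m}$
in $\chi_W$ is $\sum_is_{i,m}\tr_W(\tilde\kappa h_i[-m])$ plus a polynomial in the
$s_{j,l}$ with $0<l<m$. By induction on $m$, it suffices to show that
$D(\tilde\kappa)\ne0$, where
$D(x)=\det\bigl(\tr_{V_j}(x\,h_i[-m])\bigr)_{i,j}$ for a character $x$ of the weight
lattice. We will prove that
$$
D(x)=c\prod_{\al>0}D_\al(x),\qquad
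D_\al(x)=x^{\al/2}-q^{-m(\al,\al)}x^{-\al/2},\qquad c\ne0 .
$$

Let $U_i\cong U_{q_i}(\widehat{\mathfrak{sl}}_2)$ be generated by the currents of
colour $i$. In a two-dimensional irreducible $U_i$-module the eigenvalues of
$\psi_i^-(z)$ are $(q_i^{\pm1}z-q_i^{\mp1}z_0)/(z-z_0)$. So there $\tr(xh_i[-m])$ is a
multiple of $D_{\al_i}$. These modules generate the Grothendieck ring of $U_i$
\cite{FR}. By \eqref{twist}, on tensor products $\tr(xh_i[-m])$ obeys the Leibniz rule
with respect to $\tr(x)$. It follows that for every $W$ the function
$\tr_W(xh_i[-m])/D_{\al_i}$ is invariant under the $i$-th simple reflection.

The functions $\tr_W(x\tilde h_j[-m])$, $j\ne i$, are also invariant, because these
$\tilde h_j[-m]$ commute with $U_i$. Together with $h_i[-m]$, they form a basis of the
span of the $h_j[-m]$. Hence $D/D_{\al_i}$ is invariant. The reflection permutes the
remaining $D_\al$, so the ratio $c(x)=D/\prod_{\al>0}D_\al$ is invariant under the
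Weyl group.

The polar divisor of $c(x)$ lies in the union of the hypersurfaces
$x^\al=q^{-m(\al,\al)}$, $\al>0$. Applying the longest element of the Weyl group, we
see that it also lies in the union of the hypersurfaces $x^\al=q^{m(\al,\al)}$. The
two unions have no common component, so $c(x)$ is a Laurent polynomial.

Finally, $h_i[-m]$ acts on the highest vector of $V_j$ by
$\delta_{ij}(1-q_i^{2m})/m$. So $c(x)$ has a nonzero constant term, and all its
exponents lie in $-Q_+$. Being invariant under the Weyl group, it is constant. \qed

\section{Bases of Bethe vectors}

Let $V=V_{j_1}(z_1)\ot\dots\ot V_{j_N}(z_N)$, and let $N_i$ be the number of factors
with $j_s=i$. Recall that $\beta=\sum n_i\al_i$.

\begin{theorem}\label{T4}
Let $N_i\ge2n_i$ for all $i$, and let the $z_s$ and $\kappa_i$ be algebraically
independent over $\mathbb Q(q)$. Then the vectors $\w_\beta(t)$, where $t$ runs over
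the admissible solutions of the Bethe equations, form a basis of $V[\lambda-\beta]$.
\end{theorem}

\pf The module $V$ is irreducible \cite{FM}, and
$$
p_i(z)=\prod_{j_s=i}(1-z/z_s),\qquad r_i(z)=q_i^{-N_i}p_i(q_i^2z).
$$
By Theorem~\ref{T3}, we must show that each point of $\Sigma(\kappa)$ is admissible
and has multiplicity one. Let $\Bbbk\subset\CC$ be the algebraic closure of
$\mathbb Q(q)$. Divide the indices of a point $t$ into {\it clusters} according to
the class of $t_a$ in $\CC^\times/q^\ZZ$. Within a cluster, say that $a$ is
{\it lower} than $b$ if $q_{i_b}^{-1}t_b=q^mq_{i_a}^{-1}t_a$ with $m>0$.

\medskip\noindent{\it Step 1: the limit of zero twist.}
By Proposition~\ref{split}, $\cO_\beta$ acts on $V[\lambda-\beta]^*$ by matrices that
are rational in the $\kappa_i$ and regular at the origin. Their coefficients lie in
$\Bbbk(z_1,\dots,z_N)$. At the origin, \eqref{cart} shows that $s_{i,m}$ acts by the
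transpose of $c-\tilde h_i[m]$. In the notation of \cite{FR}, the joint spectrum
$\Sigma(0)$ therefore consists of those $t$ for which the highest monomial times
$\prod_aA_{i_a,t_a}^{-1}$ occurs in the $q$-character of $V$.

This $q$-character is the product of those of the factors. By
\cite[Section 6]{FM}, in the fundamental module with highest monomial $Y_{j,x}$ every
other monomial involves only the variables $Y_{i,xq^m}$ with $m>0$. For $V_j(z_s)$ we
have $x=q_j^{-1}z_s$. In $A_{i,t}$, the unique variable with the least power of $q$ is
$Y_{i,q_i^{-1}t}$. We conclude:
\begin{itemize}
\item[$(*)$] Each cluster of a point of $\Sigma(0)$ contains an index $a$ that is
lower than all its other indices. For some $s$ we have $t_a=z_s$ and $i_a=j_s$, and
$\omega_{j_s}$ minus the weight of the cluster is a weight of $V_{j_s}$.
\end{itemize}
In particular, $\prod_ar_{i_a}(t_a)$ has no zeros on $\Sigma(0)$. Since $\kappa$ is
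generic, it has none on $\Sigma(\kappa)$. By Lemma~\ref{ann} with $\gamma=\beta$,
$\prod_ap_{i_a}(t_a)$ has no zeros on $\Sigma(\kappa)$ either.

\medskip\noindent{\it Step 2: a closed condition independent of $V$ and $\kappa$.}
Let $t$ be any point with $\prod_ap_{i_a}(t_a)\ne0$. Put
$Q_i(z)=\prod_{i_a=i}(z-t_a)$. Let $\Gamma_i$ be the polynomial of degree less than
$n_i$ such that
\begin{equation}\label{cong}
\kappa_iq_i^{-N_i}p_i(q_i^2z)\equiv\Gamma_i(z)\,p_i(z)\pmod{Q_i(z)} .
\end{equation}
The space $\CC[z^{\pm1}]\ot U_e[\beta-\al_i]$ is a module over
$\CC[z^{\pm1}]\ot\cO_{\beta-\al_i}\supset\cO_\beta$. It has two $\cO_\beta$-linear
maps to $U_e[\beta]$,
$$
\Phi_i(z^m\ot y)=e_i[m]*y,\qquad \Phi'_i(z^m\ot y)=y*e_i[m].
$$
By Lemma~\ref{bimod}, $\cN_\beta$ is the sum of the images of
$\CC[z^{\pm1}]\ot\cM_{\beta-\al_i}$ under the maps $\Phi_ip_i-\kappa_i\Phi'_ir_i$.

Since $\pi(U_e)\subset\cM\subset U_e$, we may replace $\cM$ by $U_e$ after localizing
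at $t$. In the fibre at $t$, the polynomial $Q_i(z)$ acts by zero and $p_i(z)$ is
invertible. Thus $t\in\Sigma(\kappa)$ if and only if the maps
$\Phi_i-\Phi'_i\Gamma_i$ are not jointly surjective on the fibres at $t$. This is the
condition that $(t,\Gamma)$ lies in the support $X$ of their common cokernel. The set
$X$ is Zariski closed, is defined over $\Bbbk$, and does not depend on $V$ or
$\kappa$.

\medskip\noindent{\it Step 3: a count of dimensions.}
Fix $t\in\Sigma(\kappa)$, with clusters $C_1,\dots,C_l$. By Step 1, $\Gamma_i$ is
invertible modulo $Q_i$. Regard \eqref{cong} as $n_i$ affine equations on the $N_i$
non-constant coefficients of $p_i$. These equations are independent. Indeed, as
$N_i\ge2n_i$, the class of $p_i$ modulo $Q_i(z)Q_i(q_i^{-2}z)$ is arbitrary. In terms
of the jets of $p_i$ at the roots of $Q_i$, ordered by powers of $q$, the system is
triangular with the invertible diagonal entries $\Gamma_i$. The coefficients of the
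$p_i$ and the $\kappa_i$ are algebraically independent, so $\Bbbk(t,\Gamma)$ has
transcendence degree at least $n$ over $\Bbbk$.

In Lemma~\ref{ann}, take $G$ equal to $1$ at $t_{C_k}$ and vanishing to high order at
the other points $t_A$. This gives $B_{C_k}(t)=0$, that is,
$$
\prod_{a\in C_k}\Bigl(\Gamma_{i_a}(t_a)\prod_{b\notin C_k}
\frac{\zeta_{ba}}{\zeta_{ab}}\Bigr)=1 .
$$
Let $d_k$ be the greatest common divisor of the multiplicities of the pairs
$(i_a,t_a)$ in $C_k$. Dividing these multiplicities by $d_k$, write the left hand side
as $F_k^{d_k}$. At our point $F_k$ equals a root of unity $\epsilon_k$.

Let $Y$ consist of the pairs $(t',\Gamma')$ satisfying all the equations
$F_k=\epsilon_k$. Here $t'$ is obtained from $t$ by rescaling each cluster, keeping
the $\zeta_{ab}$ between different clusters finite and nonzero. As coordinates on
$\Gamma'$ use its jets at the points $t'_a$. The $l$ equations then fix primitive
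monomials in disjoint sets of coordinates. So $Y$ is irreducible, has dimension
$l+n-l=n$, and is defined over $\Bbbk$. It follows that $(t,\Gamma)$ is a generic
point of $Y$ over $\Bbbk$. Since it lies in $X$, we get $Y\subset X$.

\medskip\noindent{\it Step 4: all clusters have one element.}
For each $k$ choose a colour occurring in $C_k$ and a lowest index $a_k\in C_k$ of
that colour. Choose distinct factors $s_k$ with $j_{s_k}=i_{a_k}$. Keep $V$ fixed, take
a new twist $\kappa'$, and define $\Gamma'$ from $t'$ and $\kappa'$ by \eqref{cong}.
Use $c_k=t'_{a_k}$ as coordinates on $t'$.

By the choice of $a_k$, the function $F_k$ has a pole at $c_k=z_{s_k}$, and no zero of
$\Lambda_{j_{s_k}}$ cancels it. So near $c=(z_{s_k})$ the equations $F_k=\epsilon_k$
take the form
$$
(c_k-z_{s_k})^{m_k}\,u_k(c)=(\kappa')^{\gamma_k/d_k},\qquad m_k>0 .
$$
Here $\gamma_k$ is the weight of $C_k$, and $u_k$ is regular and nonzero. The left hand
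sides define a holomorphic map with an isolated zero, and such a map is open near that
zero. So along a sequence of non-resonant $\kappa'$ tending to zero there are solutions
with $c_k\to z_{s_k}$ and $c_k\ne z_{s_k}$.

These solutions lie in $Y\subset X$ and satisfy $\prod_ap_{i_a}(t'_a)\ne0$. By Step 2,
$t'\in\Sigma(\kappa')$, and so the limit of $t'$ lies in $\Sigma(0)$. By $(*)$, $a_k$ is
lower than all the other indices of $C_k$. The colour was arbitrary, so $C_k$ has only
one colour $i$. Then $\omega_i-|C_k|\al_i$ is a weight of $V_i$, which forces
$|C_k|=1$. Hence $t$ is admissible.

\medskip\noindent{\it Step 5: multiplicity one.}
On the admissible locus, the Bethe equations are the congruences \eqref{cong} with
$\Gamma_{i_a}(t_a)=\prod_{b\ne a}\zeta_{ab}/\zeta_{ba}$. By the independence shown in
Step 3, they define a smooth subscheme in the space of triples $(t,p,\kappa)$. By
generic smoothness, its fibre over the generic point $(p,\kappa)$ is reduced. \qed

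\end{document}
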